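\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Non-integer vortex densities]{Non-integer vortex densities for the Ginzburg--Landau equation with fixed boundary data and on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

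\begin{document}

\begin{abstract}
We consider the Ginzburg--Landau equation
$$
-\Delta u=\eps^{-2}(1-|u|^2)u
$$
in a ball, or in any uniformly convex domain of revolution in $\R^n$, $n\ge3$, with the boundary datum $e^{id\varphi}$. Here $\varphi$ is the angle around the $(n-2)$-dimensional axis and $d\ge2$. We determine all limits of the normalized energy measures of solutions as $\eps\to0$: they are the measures on the axis with constant density $\theta\in[d,d^2]$, and every real number in this interval occurs. Hence the limit varifold need not be integral, even though the boundary datum does not depend on $\eps$. We also show that there are at least $\eps^{-(n-2)+o(1)}$ geometrically distinct solutions, and that integrality fails on a closed manifold, namely the round sphere. The earlier counterexamples to integrality, due to Pigati and Stern, are local.
\end{abstract}

\maketitle

\section{Introduction}

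This paper deals with the concentration of energy, as $\eps\to0$, for complex-valued solutions of the Ginzburg--Landau equation
\begin{equation}\label{eq:GL}
-\Delta u=\frac{1}{\eps^2}(1-|u|^2)u
\end{equation}
on a domain or a Riemannian manifold of dimension $n\ge3$. The associated energy and the normalized energy measure are
$$
E_\eps(u)=\int e_\eps(u)\,dx,\qquad \mu_\eps(u)=\frac{e_\eps(u)}{\pi|\log\eps|}\,dx,\qquad\text{where}\quad e_\eps(u)=\frac{|\nabla u|^2}{2}+\frac{(1-|u|^2)^2}{4\eps^2}.
$$
With this normalization, a single flat vortex of degree one produces a plane of codimension two with density one in the limit.

For minimizers of the Dirichlet problem, Lin and Rivi\`ere \cite{LR} proved that the energy concentrates on an area minimizing current with integer multiplicity. Bethuel, Brezis and Orlandi \cite{BBO} treated arbitrary solutions of the Dirichlet problem with energy of order $|\log\eps|$ and obtained a stationary rectifiable varifold. Stern \cite{Stern} extended their result to closed manifolds, see also Cheng \cite{Cheng} for the Neumann problem. These compactness theorems do not say whether the varifold is \emph{integral}, i.e., whether its density takes integer values. Integrality does hold for \eqref{eq:GL} in dimension two \cite{BBH,CM}, and it holds in all dimensions for the Allen--Cahn equation \cite{HT} and the self-dual abelian Higgs model \cite{PS1}. For \eqref{eq:GL} with $n\geq 3$, the following is known. The last assertion is due to Pigati and Stern.

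\begin{theorem}\cite[Theorem 1.1 and Corollary 1.5]{PS2}\label{thm:PS}
Let $u_\eps$ solve \eqref{eq:GL} on a Riemannian manifold without boundary of dimension $n\ge3$ for a sequence $\eps\to0$, and suppose that the measures $\mu_\eps(u_\eps)$ are locally bounded. Then a subsequence of these measures converges to the sum of a measure with smooth density and the weight of a stationary rectifiable $(n-2)$-varifold. The density of the varifold belongs to $\{1\}\cup[2,\infty)$ almost everywhere.
\end{theorem}

In \cite{PS2} it is also shown that every value in $\{1\}\cup[2,\infty)$ occurs locally. The examples are rescalings of the entire solutions with helical zero sets constructed by D\'avila, del Pino, Medina and Rodiac \cite{DDMR}. They do not live on a closed manifold. If they are restricted to a ball, their boundary values change with $\eps$ and already contain the small length scale which is responsible for the excess density. To our knowledge, it has therefore remained open whether integrality holds in the two global settings, the Dirichlet problem with prescribed data and the equation on a closed manifold. We show that it fails in both.

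\medskip
Let us describe the Dirichlet problem. We write $x=(z,y)\in\C\times\R^{n-2}$ and $z=re^{i\varphi}$. Throughout the paper, $\Omega\subset\R^n$ is a smooth bounded convex domain whose boundary has positive principal curvatures and which is invariant under rotations of the variable $z$. The model case is the unit ball. We put
$$
D:=\{y\in\R^{n-2}:(0,y)\in\Omega\},
$$
identify $D$ with the axis $\{0\}\times D$, and write $|D|$ for its $(n-2)$-dimensional measure. Given an integer $d\ge2$, we consider
\begin{equation}\label{eq:Dir}
\left\{
\begin{aligned}
-\Delta u&=\eps^{-2}(1-|u|^2)u&&\quad\text{in }\Omega,\\
u&=g_\eps:=\chi(r/\eps)\,e^{id\varphi}&&\quad\text{on }\del\Omega.
\end{aligned}
\right.
\end{equation}
Here $\chi:[0,\infty)\to[0,1]$ is a fixed smooth function with $\chi=1$ on $[1,\infty)$. The choice $\chi\equiv1$ gives the datum $e^{id\varphi}\in H^{1/2}(\del\Omega;S^1)$, which is independent of $\eps$, as in \cite{BBM}. If $\chi$ vanishes near $0$, we obtain smooth data of the type used in \cite{LR,BBO}. By a solution we always mean a bounded weak solution of class $H^1$.

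Problem \eqref{eq:Dir} is invariant under the circle action
\begin{equation}\label{eq:action}
(\beta*u)(z,y):=e^{id\beta}u(e^{-i\beta}z,y),\qquad\beta\in\R/2\pi\Z.
\end{equation}
Two solutions are called \emph{geometrically distinct} if they lie on different orbits. Our first result describes all limits of the energy measures, convergence being understood in the dual of $C(\overline\Omega)$.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $d\ge2$.
\begin{enumerate}
\item[(i)] (Existence) For every real number $\theta\in[d,d^2]$ there are solutions $u_\eps$ of \eqref{eq:Dir}, defined for all small $\eps>0$, such that
$$
\mu_\eps(u_\eps)\rightharpoonup\theta\,\cH^{n-2}\res D\qquad\text{as }\eps\to0.
$$
\item[(ii)] (Multiplicity) Let $0<\alpha<n-2$. If $\eps$ is small enough, then \eqref{eq:Dir} has at least $\eps^{-\alpha}$ geometrically distinct solutions.
\item[(iii)] (Asymptotics) There is $C>0$ such that, for small $\eps$, every solution $u$ of \eqref{eq:Dir} satisfies
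\begin{equation}\label{eq:range}
\pi d\,|D|\,|\log\eps|-C\le E_\eps(u)\le\pi d^2|D|\,|\log\eps|+C.
\end{equation}
If $u_\eps$ solves \eqref{eq:Dir} for a sequence $\eps\to0$, then a subsequence of $\mu_\eps(u_\eps)$ converges to $\theta\,\cH^{n-2}\res D$ with a constant $\theta\in[d,d^2]$.
\end{enumerate}
\end{theorem}

For instance, in the unit ball of $\R^3$ with the datum $(z/|z|)^2$, minimizers concentrate on a diameter with density $2$, while general solutions realize every density between $2$ and $4$ and no other.

The source of the non-integer values is the one identified in \cite{PS2}: a bundle of $d$ simple vortices at mutual distance $\eps^\tau$ has density
\begin{equation}\label{eq:Theta}
\Theta(\tau):=d+(d^2-d)\tau,\qquad0\le\tau\le1.
\end{equation}
The difficulty is that the vortices repel each other, and nothing in \eqref{eq:Dir} singles out the scale $\eps^\tau$. We select this scale through the number of parameters in a min-max scheme. About $\eps^{-(n-2)\tau}$ linear conditions force a map to be almost invariant under \eqref{eq:action} outside the tube of radius $\eps^\tau$ around $D$. Conversely, a family with about this many parameters can be built from bundles of that width. As a result, the Lusternik--Schnirelmann values $c_p(\eps)$ of the action \eqref{eq:action} satisfy
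$$
c_p(\eps)=\pi|D|\Bigl(d\,|\log\eps|+\frac{d^2-d}{n-2}\log p\Bigr)+o(|\log\eps|)\qquad\text{for }p=\eps^{-(n-2)\tau+o(1)},\ 0<\tau<1,
$$
see Proposition~\ref{prop:levels} below. No gluing construction is needed, and the solutions of \cite{DDMR} are not used.

An $S^1$-index was applied to symmetric Ginzburg--Landau problems by Almeida and Bethuel \cite{AB}. The new point here is to let the index grow like a power of $1/\eps$ and to compute the resulting levels. Bounding a min-max value from below by imposing conditions in many small regions at once is an idea from the work of Gromov and Guth on sweepouts, see \cite{Guth}.

\medskip
We now turn to closed manifolds. Let $S^n\subset\C\times\R^{n-1}$ be the round unit sphere, and let $\Gamma:=\{(z,y)\in S^n:z=0\}$, a great sphere of codimension two.

\begin{theorem}\label{thm:sphere}
Let $n\ge3$ and $\theta\in\{1\}\cup[2,\infty)$. Then there are solutions $u_\eps$ of \eqref{eq:GL} on $S^n$, defined for all small $\eps>0$, such that
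$$
\mu_\eps(u_\eps)\rightharpoonup\theta\,\cH^{n-2}\res\Gamma\qquad\text{as }\eps\to0.
$$
\end{theorem}

By Theorem~\ref{thm:PS}, no other positive value of $\theta$ is possible. The solutions in Theorem~\ref{thm:sphere} minimize the energy among maps which are equivariant under a screw motion of $S^n$ with about $\eps^{-\tau}$ turns. For such maps, a derivative along $\Gamma$ is a large multiple of an angular derivative, and Wirtinger's inequality then controls the distance from rotational symmetry. Agudelo, K\"ubler and Weth \cite{AKW} used this device to prove radial symmetry of screw invariant solutions of nonlinear Schr\"odinger equations.

\begin{remark}
(i) The set of numbers $\theta$ for which the conclusion of Theorem~\ref{thm:main}(i) holds is closed, by a diagonal argument. The same applies to Theorem~\ref{thm:sphere}. We use this to reach the endpoints of the intervals.

(ii) Our proofs need the rotational symmetry of the domain and of the data. We make no claim about generic data or metrics. We also do not address the question, raised in \cite{PS2}, whether a uniform bound on the Morse index implies integrality.
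\end{remark}

The remaining sections are arranged in the following way. Section~\ref{sec:prelim} contains a lower and an upper energy bound which are used for both theorems. In Section~\ref{sec:minmax} we compute the min-max levels and prove Theorem~\ref{thm:main}(ii). In Section~\ref{sec:asymp} we study arbitrary solutions of \eqref{eq:Dir} and finish the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:sphere} is proved in Section~\ref{sec:sphere}. The appendix collects the facts we need from index theory.

\section{Preliminary results}\label{sec:prelim}

We use the abbreviations
$$
k:=n-2,\qquad L:=|\log\eps|,\qquad B_s:=\{z\in\C:|z|<s\}.
$$
The parameter $\eps$ is always small, and $c,C$ denote positive constants which do not depend on it. The energy of $u$ in a set $A$ is denoted by $E_\eps(u;A)$. In this section we also allow $d=1$.

It is convenient to truncate the potential. From now on we let $e_\eps(u)=\frac12|\nabla u|^2+\eps^{-2}W(u)$ with
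$$
W(u):=\tfrac14(1-|u|^2)^2\quad\text{for }|u|\le1,\qquad W(u):=(|u|-1)^2\quad\text{for }|u|>1.
$$
Then $W$ is of class $C^2$ with bounded second derivatives, and
\begin{equation}\label{eq:W}
\tfrac14(|u|-1)^2\le W(u)\le(|u|-1)^2,\qquad|u|^2\ge1-2\sqrt{W(u)}.
\end{equation}
Testing with $(1-1/|u|)^+u$ shows that $|u|\le1$ for every solution of \eqref{eq:Dir}, or of \eqref{eq:GL} on $S^n$. The same test applies to critical points of the truncated energy. Hence these critical points are exactly the solutions, and the truncation does not change their energy density.

For a function $u$ of $(z,y)$, or of $z$ alone, we define
$$
u_m(r,y):=\frac1{2\pi}\int_0^{2\pi}u(re^{i\varphi},y)e^{-im\varphi}\,d\varphi\quad(m\in\Z),\qquad u^\#:=u_d\,e^{id\varphi}.
$$
Thus $u=u^\#$ if and only if $u$ is a fixed point of the action \eqref{eq:action}.

We start from the classical lower bound of Bethuel, Brezis and H\'elein. It remains valid for the truncated potential, since replacing $u$ by $u/\max\{1,|u|\}$ does not increase the energy.

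\begin{lemma}\cite[Chapter V]{BBH}\label{lem:BBH}
There is $C=C(d)$ such that
$$
E_\eps(u;B_s)\ge\pi d\log(s/\eps)-C
$$
whenever $s\ge\eps$, $u\in H^1(B_s;\C)$ and $u=e^{id\varphi}$ on $\del B_s$.
\end{lemma}

The next lemma improves this bound for maps which are almost rotationally equivariant outside a small disc. No boundary condition is imposed.

\begin{lemma}\label{lem:lower}
Let $r_0>0$ and $\sigma\in(0,1)$. Suppose that $u_\eps\in H^1(B_{r_0};\C)$ is given for a sequence $\eps\to0$, and that
$$
q_\eps:=\int_{\eps^\sigma<r<r_0}\frac{|u_\eps-u_\eps^\#|^2}{r^2}\,dz=o(L).
$$
Then $\liminf E_\eps(u_\eps;B_{r_0})/(\pi L)\ge\Theta(\sigma)$.
\end{lemma}

\begin{proof}
We write $u=u_\eps$ and may assume that $E_\eps(u;B_{r_0})\le CL$. Fix $\sigma'\in(0,\sigma)$. The interval $(\eps^\sigma,\eps^{\sigma'})$ has measure $(\sigma-\sigma')L$ with respect to $ds/s$. By Chebyshev's inequality, it contains a radius $s=s_\eps$ such that $u|_{\del B_s}\in H^1(\del B_s)$ and
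\begin{equation}\label{eq:good}
s\int_{\del B_s}e_\eps(u)\le C,\qquad\int_0^{2\pi}|u-u^\#|^2(se^{i\varphi})\,d\varphi\le\frac{Cq_\eps}{L}=o(1).
\end{equation}
Put $v(\varphi):=e^{-id\varphi}u(se^{i\varphi})$. The first inequality in \eqref{eq:good} and \eqref{eq:W} give
\begin{equation}\label{eq:v}
\int_0^{2\pi}(|v|-1)^2\,d\varphi\le\frac{C\eps^2}{s^2}=o(1),\qquad\|v\|_{H^1(S^1)}\le C.
\end{equation}
By the second inequality in \eqref{eq:good}, the difference between $v$ and its mean value tends to zero in $L^2(S^1)$. In view of \eqref{eq:v}, it tends to zero uniformly, and the modulus of the mean value tends to $1$. After multiplying $u$ by a constant of modulus one, we thus have $v\to1$ uniformly. Consequently $v=|v|e^{i\omega}$ with a real periodic function $\omega$ which is bounded in $H^1(S^1)$.

We extend $u|_{B_s}$ to $B_{2s}$ by
$$
\bigl(1+t(|v(\varphi)|-1)\bigr)e^{i(d\varphi+t\omega(\varphi))},\qquad t=2-\frac rs,\quad s\le r\le2s.
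$$
The extension equals $e^{id\varphi}$ on $\del B_{2s}$, and its energy in $B_{2s}\setminus B_s$ is bounded by \eqref{eq:W} and \eqref{eq:v}. Lemma~\ref{lem:BBH} therefore yields
\begin{equation}\label{eq:inner}
E_\eps(u;B_s)\ge\pi d\log(s/\eps)-C.
\end{equation}
On $A:=B_{r_0}\setminus B_s$, Parseval's identity and \eqref{eq:W} give
$$
\int_A\frac{|\del_\varphi u|^2}{r^2}\,dz\ge d^2\int_A\frac{|u|^2-|u-u^\#|^2}{r^2}\,dz\ge d^2\Bigl(2\pi\log\frac{r_0}{s}-2\int_A\frac{\sqrt{W(u)}}{r^2}\,dz-q_\eps\Bigr).
$$
By the Cauchy--Schwarz inequality, the last integral is at most $C\eps\sqrt L/s=o(1)$. Together with \eqref{eq:inner} and $s\le\eps^{\sigma'}$, this shows that
$$
E_\eps(u;B_{r_0})\ge\pi dL+\pi(d^2-d)\log\frac1s-o(L)\ge\pi\Theta(\sigma')L-o(L).
$$
It remains to let $\sigma'\to\sigma$.
\end{proof}

In the next two statements, $U$ is a bounded open subset of $\R^k$ or an open subset of $\Gamma$. Its $k$-dimensional measure is $|U|$, and products of discs with $U$ carry the product metric.

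\begin{corollary}\label{cor:lower}
Let $r_0>0$ and $\sigma\in(0,1)$. Suppose that $u_\eps\in H^1(B_{r_0}\times U;\C)$ is given for a sequence $\eps\to0$, and that
$$
\int_U\int_{\eps^\sigma<r<r_0}\frac{|u_\eps-u_\eps^\#|^2}{r^2}\,dz\,dy=o(L).
$$
Then $\liminf E_\eps(u_\eps;B_{r_0}\times U)/(\pi L)\ge\Theta(\sigma)|U|$.
\end{corollary}

\begin{proof}
Pass to a subsequence which realizes the lower limit. Along a further subsequence, the inner integral is $o(L)$ for almost every $y\in U$. Now apply Lemma~\ref{lem:lower} to $u_\eps(\cdot,y)$ and use Fatou's lemma.
\end{proof}

Next we construct test maps. Fix smooth functions $\psi,\eta:[0,\infty)\to[0,1]$ such that $\psi(t)=t$ near $0$, $\psi=1$ on $[1,\infty)$, $\eta=1$ on $[0,2]$ and $\eta=0$ on $[3,\infty)$. Let $\Psi_\eps(z):=\psi(|z|/\eps)z/|z|$. For $\tau\in(0,1)$, $\rho:=\eps^\tau$ and $a\in\C$ with $|a|\le\rho$, we set
$$
V_a(z):=\prod_{l=1}^d\Psi_\eps\bigl(z-\eta(r/\rho)\,a_l\bigr),\qquad a_l:=e^{2\pi il/d}a.
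$$
This function is smooth in $(a,z)$, and
\begin{equation}\label{eq:V}
V_{e^{i\beta}a}(e^{i\beta}z)=e^{id\beta}V_a(z),\qquad V_0=\psi(r/\eps)^de^{id\varphi},\qquad V_a=e^{id\varphi}\quad\text{for }r\ge3\rho.
\end{equation}

\begin{lemma}\label{lem:upper}
Let $\tau\in(0,1)$, $\rho=\eps^\tau$ and $R>0$. For a Lipschitz function $f:U\to\C$ with $|f|\le\rho$, let $u_f(z,y):=V_{f(y)}(z)$. Then
$$
E_\eps(u_f;B_R\times U)\le\pi\Theta(\tau)|U|L+C+CL\Bigl(\bigl|\{|f|\ne\rho\}\bigr|+\|\nabla f\|_\infty^2\Bigr),
$$
where $C$ does not depend on $f$ and $\eps$.
\end{lemma}

\begin{proof}
It suffices to show that
\begin{align}
E_\eps(V_a;B_R)+\int_{B_R}|\nabla_aV_a|^2\,dz&\le CL&&\text{if }|a|\le\rho,\label{eq:up1}\\
E_\eps(V_a;B_R)&\le\pi\Theta(\tau)L+C&&\text{if }|a|=\rho.\label{eq:up2}
\end{align}
We have $|V_a|\le1$, with equality outside the discs of radius $\eps$ around the points $a_l$. Hence the potential energy is bounded. In $B_R\setminus B_{3\rho}$ the map does not depend on $a$, and its energy is $\pi d^2\log(R/(3\rho))$. In $B_{3\rho}\setminus B_{2\rho}$, all arguments of $\Psi_\eps$ have modulus at least $\rho$, so that $|\nabla_zV_a|+|\nabla_aV_a|\le C/\rho$. In $B_{2\rho}$ we have
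\begin{equation}\label{eq:gradV}
|\nabla_zV_a|+|\nabla_aV_a|\le C\sum_{l=1}^d\frac1{\max\{|z-a_l|,\eps\}}.
\end{equation}
This proves \eqref{eq:up1}.

If $|a|=\rho$, the discs of radius $c\rho$ around the points $a_l$ are disjoint and contained in $B_{2\rho}$ for some $c=c(d)>0$. For $\eps<|z-a_l|<c\rho$ we have $|\nabla_zV_a|\le|z-a_l|^{-1}+C/\rho$. Each of these $d$ annuli therefore contributes at most $\pi\log(\rho/\eps)+C$. By \eqref{eq:gradV}, the rest of $B_{2\rho}$ contributes a bounded amount. Since $d^2\log(1/\rho)+d\log(\rho/\eps)=\Theta(\tau)L$, we obtain \eqref{eq:up2}.
\end{proof}

Finally, we record some properties of $\Omega$. By convexity and symmetry, $\Omega=\{(z,y):y\in D,\ r<R(y)\}$ with a positive function $R$ on $D$. Let $\nu$ be the outer unit normal of $\del\Omega$, and let
$$
\Sigma:=\{0\}\times\del D,\qquad\delta(y):=\dist(y,\del D),\qquad\varrho(x):=\dist(x,\Sigma)=\sqrt{r^2+\delta(y)^2}.
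$$
The set $\Sigma$ has codimension three. For $n=3$ it consists of two points and carries the counting measure.

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item[(i)] On $\del\Omega$ we have $\delta(y)\le Cr^2$ and $cr^2\le(z,0)\cdot\nu\le Cr^2$.
\item[(ii)] If $Y\in C^\infty(\overline D;\R^k)$ is tangent to $\del D$, then $|(0,Y(y))\cdot\nu|\le Cr^2$ on $\del\Omega$.
\item[(iii)] If $b\in C^1(\del\Omega)$, then $\int_{\del\Omega\cap\{r>\eps\}}b\,r^{-2}=2\pi L\int_\Sigma b+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the curvatures are positive, $c|x-\tilde x|^2\le\nu(x)\cdot(x-\tilde x)\le C|x-\tilde x|^2$ for all $x,\tilde x\in\del\Omega$. The choice $\tilde x=(-z,y)$ gives the second statement in (i).

The other statements only concern a neighborhood of $\Sigma=\del\Omega\cap\{r=0\}$. At a point $(0,\xi)\in\Sigma$, the normal is fixed by the rotations. Hence $\del D$ is smooth and $\nu=(0,\nu_D(\xi))$, where $\nu_D$ is the outer normal of $D$. Near $\Sigma$, the boundary is therefore parametrized by
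$$
(z,\xi)\mapsto\bigl(z,\ \xi-\gamma(z,\xi)\nu_D(\xi)\bigr),\qquad|z|\text{ small},\ \xi\in\del D,
$$
where $\gamma$ is smooth and even in $z$, and $\gamma(0,\xi)=0$. It follows that $y=\xi+O(r^2)$, that the $y$-component of $\nu$ is $\nu_D(\xi)+O(r^2)$, and that the area element is $(1+O(r^2))\,dz\,d\xi$. This implies the remaining claims.
\end{proof}

\section{Existence and multiplicity of min-max solutions}\label{sec:minmax}

In this section we let $d\ge2$ and consider $E_\eps$ on the affine space
$$
H_\eps:=\{u\in H^1(\Omega;\C):u=g_\eps\text{ on }\del\Omega\}.
$$
To adjust our test maps to the boundary condition near $\Sigma$, we define
$$
\kappa_\eps:=\min\Bigl\{1,\Bigl(2-\frac{\delta(y)}r\Bigr)^+\Bigr\}\bigl(\chi(r/\eps)-\psi(r/\eps)^d\bigr)e^{id\varphi}.
$$
This function is bounded, invariant under \eqref{eq:action}, and vanishes outside the set $\{\delta(y)/2\le r\le\eps\}$. On that set we have $\varrho\le3r\le3\eps$ and $|\nabla\kappa_\eps|\le C/\varrho$. As $\Sigma$ has codimension three, $\kappa_\eps$ belongs to $H^1(\Omega)$.

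Let $\rho=\eps^\tau$ with $\tau\in(0,1)$, and let $f:D\to\C$ be a Lipschitz function with $|f|\le\rho$ which vanishes where $\delta(y)\le\rho$. We claim that
\begin{equation}\label{eq:corr}
u_f+\kappa_\eps\in H_\eps\qquad\text{and}\qquad E_\eps(u_f+\kappa_\eps)\le E_\eps(u_f;\Omega)+C\eps.
\end{equation}
Indeed, at a boundary point with $f(y)\neq0$, Lemma~\ref{lem:geom}(i) gives $r\ge c\sqrt\rho\ge3\rho$, so that $u_f=g_\eps$ and $\kappa_\eps=0$. At the other boundary points we have $u_f=V_0$, and $\kappa_\eps=g_\eps-V_0$ because $\delta(y)\le r$ if $r\le\eps$. Moreover, the energy density of $u_f+\kappa_\eps$ is at most $C\varrho^{-2}$ on the support of $\kappa_\eps$. This proves \eqref{eq:corr}. Taking $f=0$, we see in particular that $H_\eps$ contains a fixed point of the action.

We use the $S^1$-index of Benci \cite{Benci} in the following form. A continuous complex function $\Phi$ on an invariant subset of $H_\eps$ is called \emph{admissible} if there is $m\in\Z\setminus\{0\}$ with
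$$
\Phi(\beta*u)=e^{im\beta}\Phi(u)\qquad\text{for all $\beta$ and $u$.}
$$
For a compact invariant set $A\subset H_\eps$, we let $\ind A$ be the least number of admissible functions on $A$ which have no common zero. We put $\ind\varnothing=0$, and $\ind A=\infty$ if there are no such functions. For $p\in\N$ we define
$$
c_p(\eps):=\inf\Bigl\{\max_AE_\eps:\ A\subset H_\eps\text{ compact and invariant},\ \ind A\ge p\Bigr\}.
$$
These values are nondecreasing in $p$. They are finite, because a fixed point has infinite index. The following facts are standard, and a proof is included in the appendix.

\begin{lemma}\label{lem:index}
Let $p\in\N$, and let $S^{2p-1}$ be the unit sphere in $\C^p$.
\begin{enumerate}
\item[(i)] If $F:S^{2p-1}\to H_\eps$ is continuous and $F(e^{i\beta}w)=\beta*F(w)$, then $\ind F(S^{2p-1})\ge p$.
\item[(ii)] The number $c_p(\eps)$ is a critical value of $E_\eps$ on $H_\eps$.
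\item[(iii)] If $c_p(\eps)=c_{p+1}(\eps)$ and no fixed point of the action has this energy, then there are infinitely many critical orbits at this level.
\end{enumerate}
\end{lemma}

The main step of the paper is the computation of these levels.

\begin{proposition}\label{prop:levels}
Let $\tau\in(0,1)$, and let $p_\eps\in\N$ satisfy $L^{-1}\log p_\eps\to k\tau$ as $\eps\to0$. Then
$$
\lim_{\eps\to0}\frac{c_{p_\eps}(\eps)}{\pi L}=\Theta(\tau)|D|.
$$
\end{proposition}

\begin{proof}
We write $p=p_\eps$.

\medskip
\emph{Upper bound.} Fix $\tau'\in(\tau,1)$ and put $\rho:=\eps^{\tau'}$ and $h:=\rho L^2$. Let $Q_1,\dots,Q_K$ be the cubes of a grid of mesh $h$ in $\R^k$ which are contained in $\{y\in D:\delta(y)>\rho\}$. Choose $\xi_l\in C_c^\infty(Q_l;[0,1])$ with $|\nabla\xi_l|\le CL/h$ and $\xi_l=1$ on the concentric cube of side $(1-1/L)h$.

We need an equivariant family of coefficients for the functions $\xi_l$, most of which have modulus one. For this we use step functions as in the Hobby--Rice theorem \cite{HR}. Given $w\in S^{2p-1}$, divide $[0,1]$ into consecutive intervals $J_1(w),\dots,J_p(w)$ of lengths $|w_1|^2,\dots,|w_p|^2$. With $I_l:=(\frac{l-1}K,\frac lK)$, define
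$$
b_l(w):=K\sum_{j:\,w_j\ne0}|I_l\cap J_j(w)|\,\frac{w_j}{|w_j|},\qquad f_w:=\rho\sum_{l=1}^Kb_l(w)\,\xi_l.
$$
The $j$-th term in the first sum is bounded by $|w_j|^2$, so $b_l$ is continuous. Moreover $|b_l|\le1$ and $b_l(e^{i\beta}w)=e^{i\beta}b_l(w)$. We have $|b_l(w)|=1$ unless $I_l$ contains one of the at most $p-1$ interior division points. Therefore, uniformly in $w$,
$$
\bigl|\{|f_w|\ne\rho\}\bigr|\le\Bigl|D\setminus\bigcup_lQ_l\Bigr|+\frac CL+ph^k=o(1),\qquad\|\nabla f_w\|_\infty\le\frac{C\rho L}h=\frac CL.
$$
Here we used that $ph^k=\eps^{k(\tau'-\tau)+o(1)}$.

Let $F(w):=u_{f_w}+\kappa_\eps$, where $u_{f_w}$ is the map of Lemma~\ref{lem:upper} for the exponent $\tau'$. By \eqref{eq:corr} and the smoothness of $V$, the map $F:S^{2p-1}\to H_\eps$ is continuous. By \eqref{eq:V}, it satisfies $F(e^{i\beta}w)=\beta*F(w)$. Lemma~\ref{lem:index}(i), Lemma~\ref{lem:upper} and \eqref{eq:corr} now give
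$$
c_p(\eps)\le\max_{w}E_\eps(F(w))\le\pi\Theta(\tau')|D|L+o(L).
$$
Letting $\tau'\to\tau$ proves the upper bound.

\medskip
\emph{Lower bound.} Fix $\sigma\in(0,\tau)$, an open set $U$ with $\overline U\subset D$, and $r_0>0$ with $\overline B_{r_0}\times\overline U\subset\Omega$. Let $M:=\lceil L\rceil$ and $r_j:=2^{-j}r_0$. For each $j\ge0$ with $r_j>\eps^\sigma$, we tile the slab $(r_j/2,r_j)\times\R^k$ in the variables $(r,y)$ by cubes of side $r_j/(2M)$. Let $\mathcal Q$ be the collection of those cubes which meet $(0,r_0)\times U$. They cover $(\eps^\sigma,r_0)\times U$ up to a null set, and for small $\eps$ they correspond to subsets of $\Omega$. Their number is at most
$$
CM^{k+1}\sum_{r_j>\eps^\sigma}r_j^{-k}\le CM^{k+1}\eps^{-k\sigma}.
$$
Consider the continuous functions
$$
\Phi_{Q,m}(u):=\int_Qu_m(r,y)\,dr\,dy,\qquad Q\in\mathcal Q,\quad|m|\le M,\quad m\ne d.
$$
They are admissible, because $(\beta*u)_m=e^{i(d-m)\beta}u_m$. There are at most $CM^{k+2}\eps^{-k\sigma}$ of them, and this is less than $p$ for small $\eps$. Hence they have a common zero in every compact invariant set of index at least $p$. We may thus choose $u=u_\eps\in H_\eps$ such that
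$$
\Phi_{Q,m}(u)=0\quad\text{for all $Q,m$ as above},\qquad E_\eps(u)\le c_p(\eps)+1\le CL.
$$
We claim that for all $Q\in\mathcal Q$ and all $m\ne d$,
\begin{equation}\label{eq:poinc}
\int_Q\frac{|u_m|^2}{r^2}\,r\,dr\,dy\le\frac C{M^2}\int_Q\Bigl(|\nabla_{r,y}u_m|^2+\frac{m^2}{r^2}|u_m|^2\Bigr)r\,dr\,dy.
\end{equation}
For $|m|>M$ this is obvious. For $|m|\le M$ it is Poincar\'e's inequality, since $u_m$ has mean zero on $Q$, the side of $Q$ is at most $r/M$, and $r$ varies on $Q$ by a factor of at most two. Summing \eqref{eq:poinc} over $Q$ and $m$ and using Parseval's identity, we obtain
$$
\int_U\int_{\eps^\sigma<r<r_0}\frac{|u-u^\#|^2}{r^2}\,dz\,dy\le\frac C{M^2}\int_\Omega|\nabla u|^2\,dx\le\frac CL.
$$
Corollary~\ref{cor:lower} yields $\liminf c_p(\eps)/(\pi L)\ge\Theta(\sigma)|U|$. We conclude by letting $\sigma\to\tau$ and $U$ increase to $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
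Let $\tau:=\alpha/k\in(0,1)$ and $p:=\lceil\eps^{-\alpha}\rceil$. Fixed points of the action satisfy the hypothesis of Corollary~\ref{cor:lower} for every $\sigma<1$. Hence their energy is at least $(d^2-o(1))\pi|D|L$. Since $\Theta(\tau)<d^2$, Proposition~\ref{prop:levels} shows that, for small $\eps$, the levels $c_1(\eps)\le\dots\le c_p(\eps)$ lie below the energy of every fixed point. If they are distinct, Lemma~\ref{lem:index}(ii) gives $p$ geometrically distinct solutions. Otherwise Lemma~\ref{lem:index}(iii) gives infinitely many.
\end{proof}

\section{Asymptotics of solutions of the Dirichlet problem}\label{sec:asymp}

Proposition~\ref{prop:levels} determines the total energy of the min-max solutions, but not where it concentrates. We now locate the energy of all solutions by means of Pohozaev identities. Since the datum may be singular on $\Sigma$, we use the cut-off function
$$
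\zeta:=\min\bigl\{1,(\varrho/\eps-2)^+\bigr\}.
$$
The real scalar product of $\C$ is denoted by $\langle\cdot,\cdot\rangle$.

\begin{lemma}\label{lem:poh}
Let $X\in C^1(\overline\Omega;\R^n)$ satisfy $X\cdot\nabla\varphi=0$ for $r>0$. Then every solution $u$ of \eqref{eq:Dir} satisfies
\begin{equation}\label{eq:poh}
\int_\Omega\Bigl(e_\eps(u)\dv X-\sum_{i,j}\del_iX_j\langle\del_iu,\del_ju\rangle\Bigr)dx=\frac12\int_{\del\Omega}\zeta\,(X\cdot\nu)\Bigl(\frac{d^2}{r^2}-|\del_\nu u|^2\Bigr)+O(1),
\end{equation}
where the error term is bounded independently of $u$ and $\eps$.
\end{lemma}

\begin{proof}
By elliptic regularity, $u$ is smooth in $\overline\Omega\setminus\Sigma$. Let $x\in\overline\Omega\setminus\Sigma$ and $s:=\frac12\min\{\eps,\varrho(x)\}$. Within distance $s$ of $x$ we have $|u|\le1$ and $|\Delta u|\le s^{-2}$. At boundary points within this distance, Lemma~\ref{lem:geom}(i) gives $r\ge cs$, so that the derivatives of $g_\eps$ of order $j\le2$ are bounded by $Cs^{-j}$. Rescaled interior and boundary estimates yield $|\nabla u(x)|\le C/s$. Consequently,
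\begin{equation}\label{eq:nearSigma}
\int_{\Omega\cap\{\varrho<3\eps\}}e_\eps(u)\,dx\le C\int_{\{\varrho<3\eps\}}\varrho^{-2}\,dx\le C\eps.
\end{equation}

The tensor $T_{ij}:=e_\eps(u)\delta_{ij}-\langle\del_iu,\del_ju\rangle$ is divergence free by \eqref{eq:GL}. Hence
\begin{equation}\label{eq:T}
\int_\Omega\sum_{i,j}T_{ij}\,\del_i(\zeta X_j)\,dx=\int_{\del\Omega}\zeta\bigl(e_\eps(u)\,X\cdot\nu-\langle\del_\nu u,\del_Xu\rangle\bigr).
\end{equation}
Since $|\nabla\zeta|\le1/\eps$, it follows from \eqref{eq:nearSigma} that the left-hand sides of \eqref{eq:poh} and \eqref{eq:T} differ by $O(1)$.

On $\del\Omega\cap\{\zeta>0\}$ we have $r>\eps$ by Lemma~\ref{lem:geom}(i), and therefore $u=e^{id\varphi}$. Both $X$ and $\nu$ are orthogonal to $\nabla\varphi$. Hence, on this set,
$$
\del_Xu=(X\cdot\nu)\,\del_\nu u\qquad\text{and}\qquad e_\eps(u)=\frac12\Bigl(\frac{d^2}{r^2}+|\del_\nu u|^2\Bigr).
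$$
Inserting this in \eqref{eq:T} gives \eqref{eq:poh}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
We may assume that $0\in D$. Let $u$ be a solution of \eqref{eq:Dir}.

We first prove \eqref{eq:range}. For every $y\in D$ with $R(y)\ge\eps$, Lemma~\ref{lem:BBH} shows that the energy of $u(\cdot,y)$ is at least $\pi d\log(R(y)/\eps)-C$. The same bound is trivial if $R(y)<\eps$. Since $R(y)^2\ge c\,\delta(y)$, the function $\log R$ is integrable over $D$, and the lower bound follows. For the upper bound we take $X=x$ in \eqref{eq:poh}. The integrand on the left is $\frac k2|\nabla u|^2+n\eps^{-2}W(u)\ge k\,e_\eps(u)$, and $x\cdot\nu\ge0$. By Lemma~\ref{lem:geom}(iii) and the divergence theorem in $D$,
$$
kE_\eps(u)\le\frac{d^2}2\int_{\del\Omega\cap\{r>\eps\}}\frac{x\cdot\nu}{r^2}+C\le\pi d^2L\int_{\del D}y\cdot\nu_D+C=\pi d^2k|D|L+C.
$$

Next we take $X=(z,0)$. The integrand on the left of \eqref{eq:poh} is then $|\nabla_yu|^2+2\eps^{-2}W(u)$, and Lemma~\ref{lem:geom}(i) gives
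\begin{equation}\label{eq:tilt}
\int_\Omega|\nabla_yu|^2\,dx+\int_{\del\Omega}\zeta\,r^2|\del_\nu u|^2\le C.
\end{equation}

Now let $u_\eps$ be solutions for a sequence $\eps\to0$. By \eqref{eq:range}, a subsequence of $\mu_\eps(u_\eps)$ converges to a measure $\mu$ on $\overline\Omega$ with mass between $d|D|$ and $d^2|D|$. Let $X$ be a $C^1$ vector field whose $z$-component vanishes and which satisfies $|X\cdot\nu|\le Cr^2$ on $\del\Omega$. By \eqref{eq:tilt}, the right-hand side of \eqref{eq:poh} is bounded, and
$$
\Bigl|\int_\Omega\sum_{i,j}\del_iX_j\langle\del_iu_\eps,\del_ju_\eps\rangle\,dx\Bigr|\le C\|\nabla u_\eps\|_{L^2}\|\nabla_yu_\eps\|_{L^2}\le C\sqrt L.
$$
Dividing \eqref{eq:poh} by $\pi L$, we conclude that
\begin{equation}\label{eq:div}
\int_{\overline\Omega}\dv X\,d\mu=0\qquad\text{for every such field }X.
\end{equation}
The choice $X=(0,r^2y)$ gives $\int r^2\,d\mu=0$. Thus $\mu$ is supported in $\overline D$. Finally, let $b\in C^\infty(\overline D)$ have mean zero, and let $v\in C^\infty(\overline D)$ solve $\Delta v=b$ in $D$ with homogeneous Neumann condition. By Lemma~\ref{lem:geom}(ii), we may take $X=(0,\nabla v)$ in \eqref{eq:div}, and we get $\int b\,d\mu=0$. Hence $\mu=\theta\,\cH^k\res D$ with a constant $\theta$, and the mass bounds give $d\le\theta\le d^2$.
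\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $\theta=\Theta(\tau)$ with $\tau\in(0,1)$, and let $p_\eps:=\lceil\eps^{-k\tau}\rceil$. By Lemma~\ref{lem:index}(ii), there is a solution $u_\eps$ of \eqref{eq:Dir} with energy $c_{p_\eps}(\eps)$. By Proposition~\ref{prop:levels}, the mass of $\mu_\eps(u_\eps)$ tends to $\theta|D|$. Part (iii) then shows that $\theta\,\cH^k\res D$ is the only possible limit along a sequence $\eps\to0$, so the whole family converges. The values $\theta=d$ and $\theta=d^2$ follow by a diagonal argument.
\end{proof}

\section{Screw equivariant solutions on the sphere}\label{sec:sphere}

In this section we prove Theorem~\ref{thm:sphere}. Let $d\ge1$, and write the points of $S^n$ as $(z,y',y'')\in\C\times\C\times\R^{n-3}$. For $j\in\N$, let $H^{(j)}$ be the closed subspace of all $u\in H^1(S^n;\C)$ such that
\begin{equation}\label{eq:screw}
u(e^{ij\beta}z,e^{i\beta}y',y'')=e^{idj\beta}u(z,y',y'')\qquad\text{for all }\beta\in\R.
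\end{equation}
The functional $E_\eps$ is weakly lower semicontinuous, and it is coercive by \eqref{eq:W}. Hence it attains its minimum on $H^{(j)}$. This space is the fixed point set of an isometric circle action which preserves $E_\eps$. By the principle of symmetric criticality \cite{Palais}, every minimizer solves \eqref{eq:GL} on $S^n$.

The following inequality takes the place of \eqref{eq:poinc}, compare \cite[Lemma 2.2]{AKW}.

\begin{lemma}\label{lem:wirt}
Every $u\in H^{(j)}$ satisfies
$$
\int_{S^n}|u-u^\#|^2\le\frac1{j^2}\int_{S^n}|\nabla u|^2.
$$
\end{lemma}

\begin{proof}
Let $Z$ be the vector field which generates the rotations of $y'$. Then $|Z|=|y'|\le1$. Differentiating \eqref{eq:screw} gives $j(\del_\varphi u-idu)=-\del_Zu$. By Parseval's identity on the circles where only $\varphi$ varies,
$$
\int_{S^n}|u-u^\#|^2\le\int_{S^n}|\del_\varphi u-idu|^2=\frac1{j^2}\int_{S^n}|\del_Zu|^2\le\frac1{j^2}\int_{S^n}|\nabla u|^2.\qedhere
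$$
\end{proof}

\begin{proposition}\label{prop:sphere}
Let $\tau\in(0,1)$ and $j:=\lceil\eps^{-\tau}\rceil$, and let $u_\eps$ minimize $E_\eps$ on $H^{(j)}$. Then
$$
\mu_\eps(u_\eps)\rightharpoonup\Theta(\tau)\,\cH^{k}\res\Gamma\qquad\text{as }\eps\to0.
$$
\end{proposition}

\begin{proof}
We identify $B_1\times\Gamma$ with $S^n\cap\{r<1\}$ through the map $(z,y)\mapsto(z,\sqrt{1-r^2}\,y)$, which commutes with the rotations of $z$ and of $y'$. In these coordinates the round metric is
$$
\frac{dr^2}{1-r^2}+r^2d\varphi^2+(1-r^2)g_\Gamma.
$$
For $r_0\le\frac12$, energies and integrals over subsets of $B_{r_0}\times\Gamma$ therefore change by a factor $1+O(r_0^2)$ if the round metric is replaced by the product metric.

We first bound the total energy. Fix $\tau'\in(\tau,1)$, let $\rho:=\eps^{\tau'}$, and define
$$
f(y):=\rho\min\{1,L|y'|\}\Bigl(\frac{y'}{|y'|}\Bigr)^j\qquad\text{for }y=(y',y'')\in\Gamma,
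$$
with $f=0$ where $y'=0$. Then $|f|\le\rho$ and
$$
\bigl|\{|f|\ne\rho\}\bigr|=o(1),\qquad\|\nabla f\|_\infty\le C\rho Lj=o(1).
$$
Consider the map $u_f$ of Lemma~\ref{lem:upper} for the exponent $\tau'$. It equals $e^{id\varphi}$ for $r\ge3\rho$, and so it extends to $S^n$. Since $f(e^{i\beta}y',y'')=e^{ij\beta}f(y)$, it follows from \eqref{eq:V} that $u_f\in H^{(j)}$. For fixed $r_0$, its energy in $\{r\ge r_0\}$ stays bounded as $\eps\to0$. Lemma~\ref{lem:upper} therefore gives
$$
\limsup_{\eps\to0}\frac{E_\eps(u_\eps)}{\pi L}\le(1+Cr_0^2)\,\Theta(\tau')|\Gamma|.
$$
Letting $r_0\to0$ and $\tau'\to\tau$, we find that
\begin{equation}\label{eq:mass}
\limsup_{\eps\to0}\frac{E_\eps(u_\eps)}{\pi L}\le\Theta(\tau)|\Gamma|.
\end{equation}

Now let $\mu$ be the limit of $\mu_\eps(u_\eps)$ along some sequence $\eps\to0$, and let $\sigma\in(0,\tau)$. By Lemma~\ref{lem:wirt} and \eqref{eq:mass},
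$$
\int_{S^n\cap\{r>\eps^\sigma\}}\frac{|u_\eps-u_\eps^\#|^2}{r^2}\le C\eps^{2(\tau-\sigma)}L\to0.
$$
Corollary~\ref{cor:lower} shows that $\mu(\overline B_{r_0}\times\overline U)\ge(1-Cr_0^2)\Theta(\sigma)|U|$ for every open set $U\subset\Gamma$. We let $r_0\to0$ and $\sigma\to\tau$, and then let $U$ shrink to an arbitrary compact subset of $\Gamma$. This gives $\mu\ge\Theta(\tau)\cH^k\res\Gamma$. By \eqref{eq:mass}, equality holds. As the limit does not depend on the sequence, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
For $d=1$, Proposition~\ref{prop:sphere} gives $\theta=1$. For $d\ge2$ it gives every $\theta\in(d,d^2)$, and these intervals cover $(2,\infty)$. The value $\theta=2$ follows by a diagonal argument.
\end{proof}

\appendix

\section{}

Here we prove Lemma~\ref{lem:index}. The arguments are the usual ones of Lusternik--Schnirelmann theory, see \cite{Benci} and \cite[Chapter II]{Struwe}. We use Dold's version of the Borsuk--Ulam theorem \cite{Dold}: if a nontrivial finite group acts freely on two spheres $S^a$ and $S^b$ and there is a continuous equivariant map $S^a\to S^b$, then $a\le b$.

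\begin{proof}[Proof of Lemma~\ref{lem:index}]
(i) Let $\Phi_1,\dots,\Phi_N$ be admissible functions on $F(S^{2p-1})$ with no common zero, and let $m_1,\dots,m_N$ be the corresponding integers. With $\Phi=(\Phi_1,\dots,\Phi_N)$, consider
$$
\frac{\Phi\circ F}{|\Phi\circ F|}:S^{2p-1}\to S^{2N-1}.
$$
Choose a prime $q>\max_j|m_j|$. The subgroup $\Z_q$ of the circle acts freely on $S^{2p-1}$ by scalar multiplication, and freely on $S^{2N-1}$ with the weights $m_j$. The map above is equivariant, so that $p\le N$.

\medskip
(ii), (iii) After translation by a fixed point, \eqref{eq:action} becomes a continuous orthogonal action on $H^1_0(\Omega;\C)$. The functional $E_\eps$ is invariant, coercive and of class $C^1$. Since $\nabla W$ is Lipschitz, Rellich's theorem shows that $E_\eps$ satisfies the Palais--Smale condition. In particular, the set $K_c$ of critical points at a level $c$ is compact and invariant.

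Every admissible function on a compact invariant set has an admissible extension to $H_\eps$. To see this, take any continuous extension $\tilde\Phi$ and replace it by $u\mapsto\frac1{2\pi}\int_0^{2\pi}e^{-im\beta}\tilde\Phi(\beta*u)\,d\beta$.

Let $l\in\{0,1\}$, and suppose that $c:=c_p(\eps)=c_{p+l}(\eps)$. We claim that
\begin{equation}\label{eq:indK}
\ind K_c\ge l+1.
\end{equation}
Suppose not. If $l=0$, then $K_c$ is empty and we put $O:=\varnothing$. If $l=1$, there is an admissible function $\Phi_0$ on $H_\eps$ with no zero on $K_c$, and we put $O:=\{\Phi_0\ne0\}$. In both cases $O$ is an open invariant neighborhood of $K_c$. By the equivariant deformation lemma \cite[Section II.3]{Struwe}, there are $t>0$ and a continuous equivariant map $G:H_\eps\to H_\eps$ with
$$
G\bigl(\{E_\eps\le c+t\}\setminus O\bigr)\subset\{E_\eps\le c-t\}.
$$
Choose a compact invariant set $A\subset\{E_\eps\le c+t\}$ with $\ind A\ge p+l$. The set $A\setminus O$ is compact and invariant, and its index is at least $p$. Otherwise, extending the functions which realize its index and adding $\Phi_0$ if $l=1$ would give $\ind A<p+l$. Admissible functions pull back under $G$, so $\ind G(A\setminus O)\ge p$ as well. This implies $c_p(\eps)\le c-t$, a contradiction. Hence \eqref{eq:indK} holds.

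For $l=0$, \eqref{eq:indK} is statement (ii). To prove (iii), suppose that $K_c$ consists of the distinct orbits of $v_1,\dots,v_N$, none of which is a fixed point. The isotropy groups are then finite, and we let $m$ be a positive common multiple of their orders. The formula $\Phi(\beta*v_j):=e^{im\beta}$ defines an admissible function on $K_c$ with no zero. Thus $\ind K_c\le1$, which contradicts \eqref{eq:indK} for $l=1$.
\end{proof}

\end{document}
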